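\documentclass{amsart}
\usepackage{amssymb,stmaryrd,hyperref}
\swapnumbers
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\M}{\mathfrak M}
\newcommand{\m}{\mathfrak m}
\newcommand{\rb}{\overline\rho}
\newcommand{\eb}{\overline\varepsilon}
\newcommand{\uu}{\llbracket u\rrbracket}
\newcommand{\CM}{\mathrm{CM}}
\DeclareMathOperator{\Mat}{Mat}
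\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\quo}{quo}
\DeclareMathOperator{\rmd}{rem}

\title{Kisin modules, Calogero--Moser spaces and Serre weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F80, 11F33}
\keywords{Kisin modules, Breuil--M\'ezard conjecture, Cherednik algebras}

\begin{document}

\begin{abstract}
Let $K/\mathbb Q_p$ have ramification index $e\ge2$, and let $\rb$ be a general maximally nonsplit mod $p$ representation of $G_K$, of any dimension, whose weight is a tuple of $(p-1)$-restricted partitions. We consider Hodge types given by partitions of the same total size, subject to a bound of the form $\sum r<e(p-1)$. We show that the crystalline deformation rings of $\rb$ are smoothly equivalent to local rings of closures of Schubert cells in Calogero--Moser spaces. We deduce the Breuil--M\'ezard formula for these rings and compute its coefficients. They are multiplicities of standard modules for the rational Cherednik algebra of the symmetric group in characteristic $p$. In particular, the corresponding multiplicities on the Emerton--Gee stack do not depend on $K$. The weights may lie in high alcoves and on their walls.
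\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivations and overview}

\subsubsection{Serre weights and Breuil--M\'ezard multiplicities}
In dimension $2$, a mod $p$ Galois representation is automorphic of a given Serre weight exactly when its restrictions at $p$ have crystalline lifts of that weight, under the usual global hypotheses \cite{GLS15}. Gao \cite{Gao15} asked how much of this survives in higher dimension when $p$ ramifies.

The expected answer is given in \cite{GHS18}. The Breuil--M\'ezard conjecture \cite{BM02,EG23} asserts that the Hilbert--Samuel multiplicity of the special fibre of a crystalline deformation ring of $\rb$ has the form $\sum_\sigma[V:\sigma]\,m_\sigma(\rb)$. Here $V$ is the algebraic representation attached to the Hodge type. The Serre weights of $\rb$ should be the $\sigma$ with $m_\sigma(\rb)>0$. This recipe says nothing explicit until the numbers $m_\sigma(\rb)$ are computed. Our aim is to compute them for wildly ramified $\rb$ over ramified fields, in any dimension and beyond the lowest alcove.

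\subsubsection{A local model}
Let $p>2$. Let $K/\mathbb Q_p$ be finite, with uniformizer $\pi$, residue field $k$ of degree $f$, and ramification index $e\ge2$. Wild ramification is allowed. Let $\cO$ be the ring of integers of a large coefficient field, with uniformizer $\varpi$ and residue field $\F$. Label the embeddings of $K$ as $\kappa_{ij}$, where $i\in\Z/f$ records the embedding of $k$ and $0\le j<e$. Put $\pi_{ij}=\kappa_{ij}(\pi)$.

The cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$. We write $\omega_i$ for the reduction, on inertia, of a crystalline character with weight $1$ at one $\kappa_{ij}$ and weight $0$ elsewhere. We will refer to the following data as \textbf{(SET)}.
\begin{itemize}
\item An integer $d\ge2$, and partitions $\mu_i$ of integers $N_i$ with at most $d$ parts, such that
\[
\mu_{i,a}-\mu_{i,a+1}\le p-2\quad(1\le a\le d),\qquad \mu_{i,1}<e(p-d).
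\]
Here $\mu_{i,d+1}=0$. Note that $d<p$.
\item An upper triangular $\rb:G_K\to\GL_d(\F)$ with diagonal $\chi_1,\dots,\chi_d$, where $\chi_a|_{I_K}=\eb^{\,d-a}\prod_i\omega_i^{\mu_{i,a}}$. For $a\ne b$ we assume that the character $\chi_a/\chi_b$ of $G_K$ is not a power of $\eb$. This holds for general unramified twists.
\item Partitions $\lambda_{ij}$ with at most $d$ parts, such that
\[
\textstyle\sum_j|\lambda_{ij}|=N_i,\qquad \sum_j\lambda_{ij,1}<e(p-d).
\]
The Hodge type $\lambda$ has weights $r_{ij,a}=\lambda_{ij,a}+d-a$ at $\kappa_{ij}$. So the bound reads $\sum_jr_{ij,1}<e(p-1)$. We say that $\lambda$ is of \emph{Serre type} if $\lambda_{ij}=0$ for $j\neq0$.
\end{itemize}

We call $\rb$ \emph{nondegenerate} if each of its $d-1$ extension classes between adjacent characters avoids $f$ explicit hyperplanes (Definition \ref{nondeg}). Such $\rb$ are dense in an irreducible component $\cX_\mu$ of the reduced Emerton--Gee stack. They have only scalar endomorphisms. Let $R^\lambda$ be the crystalline deformation ring of Hodge type $\lambda$ \cite{Kis08}.

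The Calogero--Moser space $\CM_N$ is, roughly, the moduli space of pairs of $N\times N$ matrices with $[Y,X]-1$ of rank at most one. In characteristic $0$, the locus where $X$ has a given spectrum is a disjoint union of cells, indexed by one partition for each eigenvalue. Let $\Lambda_i\subset\CM_{N_i,\cO}$ be the closure of the cell with partition $\lambda_{ij}$ at the eigenvalue $\pi_{ij}$.

\begin{thm}\label{thmA}
With notations in \textup{(SET)}, suppose that $\rb$ is nondegenerate. There are points $x_i\in\CM_{N_i}(\F)$, independent of $\lambda$, with the following properties.
\begin{enumerate}
\item $\rb$ has a crystalline lift of Hodge type $\lambda$ if and only if $x_i\in\Lambda_i$ for all $i$.
\item In that case, $R^\lambda$ and the completed local ring of $\prod_i\Lambda_i$ at $(x_i)$ become isomorphic after adjoining finitely many formal variables to each.
\end{enumerate}
\end{thm}

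\subsubsection{Multiplicities}
Let $V(\nu)$ and $L(\nu)$ be the Weyl module and the simple module of $\GL_d$ with highest weight $\nu$. For a tuple $\nu=(\nu_i)$ of $p$-restricted partitions, $F(\nu)=\bigotimes_iL(\nu_i)$ is a Serre weight of $\GL_d(k)$. Put $V(\lambda)=\bigotimes_{i,j}V(\lambda_{ij})$.

If $\nu$ is a $p$-restricted partition of $N$, the Schur functor takes $L(\nu)$ to a simple $\F[S_N]$-module $D_\nu$. Let $\Delta(D_\nu)$ be the associated standard module of the rational Cherednik algebra at $t=0$. It defines a coherent sheaf on an open subset of $\CM_{N,\F}$ (Subsection \ref{cher}), and the points of Theorem \ref{thmA} lie in these open subsets. We write $\mathrm{mult}$ for Hilbert--Samuel multiplicity.

\begin{thm}\label{thmB}
In the situation of Theorem \ref{thmA},
\[
\mathrm{mult}(R^\lambda/\varpi)=\sum_\nu[V(\lambda):F(\nu)]\,m_\nu(\rb),
\qquad
m_\nu(\rb)=\prod_i\frac{\mathrm{mult}_{x_i}\Delta(D_{\nu_i})}{N_i!}\in\Z_{\ge0}.
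\]
The sum is over tuples of $p$-restricted partitions $\nu_i$ of $N_i$ that dominate $\mu_i$.
\end{thm}

In characteristic $p$, the locus in $\CM_N$ where $X$ is nilpotent has one irreducible component for each partition $\mu$ of $N$. Let $a(\nu,\mu)$ be the generic length of $\Delta(D_\nu)$ along this component, divided by $N!$. For the partitions $\mu$ in (SET) this is a non-negative integer, and $a(\mu,\mu)=1$. It depends only on $p$, $\nu$ and $\mu$.

\begin{thm}\label{thmC}
For $\mu$ and $\lambda$ as in \textup{(SET)}, the multiplicity of $\cX_\mu$ in the special fibre of the crystalline stack of Hodge type $\lambda$ is
\[
\prod_i\ \sum_{\nu}\Big[\bigotimes_jV(\lambda_{ij}):L(\nu)\Big]\,a(\nu,\mu_i),
\]
where $\nu$ runs over the $p$-restricted partitions of $N_i$. In particular it depends only on $p$ and on the partitions, and not on $K$ or $d$.
\end{thm}

Let $\nu$ be as in Theorem \ref{thmB}, with $\nu_{i,1}<e(p-d)$. Then $F(\nu)$ is an integer combination of the $V(\lambda)$ in (SET). So any solution of the Breuil--M\'ezard conjecture has $m_{F(\nu)}(\rb)=m_\nu(\rb)$, and its cycle for $F(\nu)$ contains $\cX_\mu$ with multiplicity $\prod_ia(\nu_i,\mu_i)$. The recipe of \cite{GHS18} thus becomes explicit:
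\[
F(\nu)\text{ is predicted for }\rb\iff x_i\in\operatorname{Supp}\Delta(D_{\nu_i})\text{ for all }i.
\]
The existence of a crystalline lift of Serre type $\nu$ is the same condition, with Specht modules in place of the $D_{\nu_i}$.

\begin{rem}
If $e\ge2(d-1)$ and $p\ge2d$, the bound $\nu_{i,1}<e(p-d)$ holds for every $p$-restricted weight with $\nu_{i,d}=0$. So every Serre weight is within the bound after a twist.

We do not, however, compute all multiplicities. The method needs $|\mu_i|=\sum_j|\lambda_{ij}|$ and $\mu_{i,d}\le p-2$, which is essentially the range seen by the Schur functor. Our results are also purely local. We do not prove that the predicted weights are automorphic.
\end{rem}

\subsubsection{Earlier work}
For unramified $K$ and generic tame types, Breuil--M\'ezard cycles were constructed in \cite{LLLM23,FL23}. For ramified $K$, Bartlett \cite{Bar21,Bar23} obtained cycle relations when the sum of the weights is at most about $p+e$. Bartlett, Le Hung and Levin \cite{BLL26} treat every $K$, for $d=3$ and minimal regular weight. They leave the determination of the cycles for ramified $K$ open.

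Our equation \eqref{adm} is essentially the truncated monodromy equation of \cite{BLL26}, and the rank two computation in Section \ref{shape} follows the ideas of \cite{GLS15}. Over $\mathbb C$, the links between Calogero--Moser spaces, Schubert cells, differential operators and Cherednik algebras are due to Wilson \cite{Wil98}, Etingof--Ginzburg \cite{EtG02}, Mukhin--Tarasov--Varchenko \cite{MTV14} and Bellamy \cite{Bel12,Bel13}. We do not use the results of \cite{Gao15}; see Remark \ref{gao}.

\subsection{Structure of the paper}
In Section \ref{CM} we attach a point of $\CM_N$ to a connection $\nabla$ with a cyclic vector $v$. This point does not change when $\nabla$ is replaced by $\nabla+v\otimes\xi$, the ``feedback'' transformation of control theory.

In Section \ref{conn} we write the crystalline condition on a Kisin module as an integral equation. In Section \ref{shape} we show that all the lifts in question have the same Kisin module modulo $\varpi$, and that it has a cyclic vector.

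In Section \ref{final} we solve the integral equation by feedback and prove the theorems.

\subsection{Notations}
Partitions are ordered by dominance. We write $[a_1,\dots,a_d]$ for a diagonal matrix and $y'$ for $dy/du$. The letter $\cO'$ denotes the ring of integers of a finite extension of $\cO[1/p]$. Let $E(u)$ be the Eisenstein polynomial of $\pi$, and let $K_\infty=K(\pi^{1/p^\infty})$.

From Section \ref{conn} on, series and matrices are tuples indexed by $i\in\Z/f$, with $\varphi(y)_i(u)=y_{i-1}(u^p)$. We often drop $i$. For example, $E_i=\prod_j(u-\pi_{ij})$. Over a coefficient ring $R$, \emph{integral} means with entries in $R\uu$.

We use covariant Kisin modules, so that $\M\subset\varphi^*\M$ when the weights are non-negative. The \emph{matrix} $A$ of a basis $\boldsymbol e$ of $\M$ is defined by $\boldsymbol e=\varphi(\boldsymbol e)A$. A change of basis replaces $A$ by $\varphi(g)^{-1}Ag$. A crystalline character with weights $r_{ij}$ has $A_i=\text{unit}\cdot\prod_j(u-\pi_{ij})^{r_{ij}}$. Finally we put
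\[
h=e(p-1)-1,\qquad c=\frac{p}{\varphi(E)-u^{ep}}\in W(k)\llbracket u^p\rrbracket^\times .
\]

\section{Calogero--Moser spaces in mixed characteristic}\label{CM}

This section contains no Galois theory. We construct charts on $\CM_N$, describe its cells, and compute their reductions modulo $p$.

\subsection{Connections with a cyclic vector}
Let $\CM_N$ classify locally free modules $U$ of rank $N$ with $X,Y\in\End U$, $\alpha\in U$ and $\beta\in U^*$, such that
\[
[Y,X]+\alpha\beta=1
\]
and $\beta$ generates $U^*$ under $X$ and $Y$. This is a Nakajima quiver variety. The group $\GL_N$ acts freely on such data, so the moment map is smooth, and $\CM_N$ is smooth and quasi-projective over $\Z$ of relative dimension $2N$. Let $\CM_N^\circ$ be the open subset where $\alpha$ also generates $U$. In characteristic $0$ both are Wilson's space.

Let $U_k^*$ be the span of the $\beta X^bY^a$ with $a<k$. By the commutation relation it is stable under $X$. Moreover $U^*_{k+1}/U^*_k$ is generated under $X$ by $\beta Y^k$, and $Y$ maps it onto the next quotient, commuting with $X$. So over a field the dimensions of these quotients form a partition of $N$, the \emph{shape} of the point. The shape can only decrease under specialization. Each generalized eigenspace of $X$ has a shape in the same way.

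Let $(R,\m)$ be a complete Noetherian local ring. A \emph{triple} $(F,\nabla,v)$ consists of a free $R\uu$-module $F$ of rank $d$, a derivation $\nabla$ of $F$ over $d/du$, and a vector $v$ whose Wronskian $v\wedge\nabla v\wedge\dots\wedge\nabla^{d-1}v$ is nonzero modulo $\m$. Let $W$ be the Weierstrass polynomial of the Wronskian, and $N$ its degree. Let $F_k$ be the span of $v,\dots,\nabla^{k-1}v$. Then $U=F/F_d$ is free of rank $N$ over $R$.

Each $y\in R\uu[1/W]$ is uniquely $y^++y^-$, with $y^+\in R\uu$ and $y^-\in R[u][1/W]$ of negative degree. So each $x\in U$ has a unique representative
\[
s(x)=\sum_{k<d}f_k(x)\nabla^kv\in F,\qquad f_k(x)^+=0 .
\]
Let $\beta_k(x)$ be the coefficient of $u^{-1}$ in the expansion of $f_k(x)$ at infinity. Put
\[
X=u,\qquad Yx=\nabla s(x)\bmod F_d,\qquad\alpha=\nabla^dv\bmod F_d,\qquad\beta=\beta_{d-1}.
\]

\begin{prop}\label{chart}\hfill
\begin{enumerate}
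\item This is a point of $\CM_N(R)$ with $U_d^*=U^*$. The annihilator of $U^*_{d-k}$ is $(F\cap F_k[1/W])/F_k$.
\item Every point of $\CM_N(R)$ with $U_d^*=U^*$ and $X$ nilpotent modulo $\m$ comes from a triple. If $R'\to R$ is surjective, every lift to $R'$ of the point of a triple comes from a lift of the triple.
\item The point does not change if $\nabla$ is replaced by $\nabla+v\otimes\xi$ with $\xi\in F^*$.
\item If $v$ generates $F$ under $\nabla$, the point lies in $\CM_N^\circ$, and
\[
\End F=v\otimes F^*+\nabla(\End F).
\]
\end{enumerate}
\end{prop}

\begin{proof}
We have $us(x)-s(Xx)=\sum_k\beta_k(x)\nabla^kv$. This gives $f_k(x)=\beta_k\varrho x$, where $\varrho=(u-X)^{-1}$. Applying $\nabla$ to it gives $[Y,X]+\alpha\beta=1$.

Write $\nabla^dv=-\sum_kc_k\nabla^kv$, and set $f_{-1}=0$ and $\beta_{-1}=0$. Then
\begin{equation}\label{fY}
f_k(Yx)=\big(f_k(x)'+f_{k-1}(x)-c_kf_{d-1}(x)\big)^-.
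\end{equation}
Taking coefficients of $u^{-1}$, and using the definition of $\alpha$, we get
\begin{equation}\label{rec}
\beta_{k-1}=\beta_kY+\beta c_k^+(X),\qquad c_k^-=-\beta_k\varrho\alpha .
\end{equation}
So $\beta_k,\dots,\beta_{d-1}$ generate $U^*_{d-k}$ under $X$. As $s$ is injective, (1) follows. The equality $\beta_{-1}=0$ reads
\begin{equation}\label{lin}
\beta Y^d+\sum_{k<d}\beta c_k^+(X)Y^k=0 .
\end{equation}

Conversely, take a point as in (2) and series $c_k^+$ satisfying \eqref{lin}. Define $\beta_k$ and $c_k^-$ by \eqref{rec}, and put $f_k(x)=\beta_k\varrho x$. The identity
\[
\varrho Y=Y\varrho-\varrho^2+\varrho\alpha\beta\varrho
\]
gives \eqref{fY}. Consider the module over $R\uu[1/\det(u-X)]$ with basis $\nabla^kv$, $k<d$, and with the connection defined by the $c_k$. By \eqref{fY} and \eqref{rec}, its submodule $F=F_d+s(U)$ is stable under $\nabla$. Since $U_d^*=U^*$, the map $s$ is injective modulo $\m$. Hence $F$ is $R$-flat and $F/\m F$ is torsion free, so $F$ is free.

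Triples therefore correspond to points together with a solution of \eqref{lin}. That equation is affine in the $c_k^+$, and its linear part is onto $U_d^*=U^*$. This proves (2).

The change in (3) preserves each $F_k$ and the coordinate $f_{d-1}$. So it changes $s(x)$ by an element of $F_{d-1}$, and it preserves $Y$, $\alpha$ and $\beta$.

For (4), a submodule of $U$ that contains $\alpha$ and is stable under $X,Y$ has a $\nabla$-stable preimage in $F$. So it is all of $U$. Finally, $\nabla^kv\otimes\xi\equiv(-1)^kv\otimes\nabla^k\xi$ modulo $\nabla(\End F)$.
\end{proof}

By (1), a triple over a field has shape $\lambda$ exactly when $v\wedge\dots\wedge\nabla^{k-1}v$ vanishes to order $\lambda_d+\dots+\lambda_{d-k+1}$ for each $k$. For a triple over $\cO'$, the same rule gives the shape of the generic fibre at each root of $W$. In characteristic $0$ the rule says that, in a suitable horizontal basis, the coordinates of $v$ vanish to the orders $\lambda_a+d-a$. We call these orders the \emph{exponents}.

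\subsection{Cells}
For a partition $\lambda$ of $N$, let $\Omega_\lambda$ be the locus in a fibre of $\CM_N$ where $X$ is nilpotent and the shape is $\lambda$. Let $\Lambda_\lambda\subset\CM_{N,\cO}$ be the closure of the characteristic $0$ locus $\Omega_\lambda$.

\begin{lemma}\label{cells}
Over any field, $\Omega_\lambda$ is irreducible of dimension $N$. In characteristic $0$ it is closed. The special fibre of $\Lambda_\lambda$ lies in $\bigcup_{\mu\le\lambda}\Omega_\mu$, and it contains $\Omega_\lambda$ as a reduced open subscheme.
\end{lemma}

\begin{proof}
Take $d\ge N$ and put $g_k=\lambda_{d-k}-\lambda_{d-k+1}$. Saturating the $F_k$, we see that a triple over a field has shape $\lambda$ if and only if $F$ has a basis with
\begin{equation}\label{hess}
v=u^{\lambda_d}e_1,\qquad \nabla e_k=u^{g_k}e_{k+1}+\sum_{l\le k}b_{lk}e_l ,
\end{equation}
where the first term is absent for $k=d$.

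For $2\le l\le k$, replacing $e_k$ by $e_k+ye_{l-1}$ adds $yu^{g_{l-1}}$ to $b_{lk}$ and otherwise changes only rows above the $l$-th. Working upwards, we can arrange that $\deg b_{lk}<g_{l-1}$. By Proposition \ref{chart}(3) we may also assume that $\deg b_{1k}<\lambda_d$. This leaves $d\lambda_d+\sum_k(d-k)g_k=N$ coefficients. We obtain a morphism $\mathbb A^N\to\CM_N$ over $\Z$ whose image in each fibre is $\Omega_\lambda$. So $\Omega_\lambda$ is irreducible of dimension at most $N$.

In characteristic $0$, the exponents are the roots of the indicial polynomial of $\nabla^d+\sum c_k\nabla^k$. So they are preserved when a triple with $W=u^N$ specializes. The $\Omega_\lambda$ are then closed, and are the components of a locus defined by $N$ equations. Hence they have dimension $N$.

It follows that the special fibre of $\Lambda_\lambda$ has pure dimension $N$. It contains $\Omega_\lambda$, which is the image of $\mathbb A^N$. All its shapes are $\le\lambda$, so $\Omega_\lambda$ is open in it and has dimension $N$.

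Let $R$ be the completed local ring of $\Lambda_\lambda$ at a closed point of this open set. It is reduced, and each $U^*/U^*_k$ has constant rank, so is free. Choose a triple over $R$. By Proposition \ref{chart}(1), the saturations of the $F_k$ are direct summands of $F$, and so the triple has the form \eqref{hess}. Thus $\mathbb A^N\to\Lambda_\lambda$ has a section over $R$. Comparing dimensions shows that $R$ is formally smooth over $\cO$.
\end{proof}

Now let $z_j\in\varpi\cO$ be distinct, and let $\lambda_j$ be partitions of total size $N$. In the generic fibre, consider the locus where $X$ has shape $\lambda_j$ at the eigenvalue $z_j$. Taking diagonal blocks identifies it with $\prod_j\Omega_{\lambda_j}$ \cite[Lemmas 6.3, 7.1]{Wil98}. The shapes agree because the off-diagonal blocks of $Y$ carry $U^*$ into $U_1^*$. So this locus is closed and irreducible of dimension $N$. We denote its closure in $\CM_{N,\cO}$ by $\Lambda_{z,\lambda}$. The scheme $\Lambda_i$ of the introduction is the case $z_j=\pi_{ij}$, $\lambda_j=\lambda_{ij}$.

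\subsection{Standard modules}\label{cher}
Let $H$ be the $\cO$-algebra generated by $\cO[x_1,\dots,x_N]$, $\cO[y_1,\dots,y_N]$ and $S_N$. The group permutes the variables, and
\[
[y_a,x_b]=s_{ab}\quad(a\neq b),\qquad[y_a,x_a]=-\sum_{b\ne a}s_{ab},
\]
where $s_{ab}$ is a transposition. As a module, $H=\cO[y]\otimes\cO[S_N]\otimes\cO[x]$. The algebra $H$ is finite over the central subring $P=\cO[x]^{S_N}\otimes\cO[y]^{S_N}$. Let $Z$ be its centre.

For an $S_N$-module $M$, put $\Delta(M)=H\otimes_{\cO[x]\rtimes S_N}M$, where the $x_a$ act on $M$ by zero. This functor is exact. Define $\Delta(z,\lambda)$ in the same way from the Specht lattice $\bigotimes_jS^{\lambda_j}$ of the Young subgroup $\prod_jS_{|\lambda_j|}$, with $x_a$ acting by $z_j$ on the $j$-th block. We use two results in characteristic $0$.
\begin{itemize}
\item $\Spec Z[1/p]$ is the generic fibre of $\CM_{N,\cO}$, and $P$ corresponds to the characteristic polynomials of $X$ and $Y$ \cite[Thm.~11.16]{EtG02}.
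\item $\Delta(z,\lambda)[1/p]$ is free of rank $N!$ over the generic fibre of $\Lambda_{z,\lambda}$. See \cite[Thm.~1.2]{Bel13} and the paragraph after it, and \cite[Thm.~1.1]{Bel12}.
\end{itemize}
Bellamy exchanges the roles of $x$ and $y$, and labels a cell by its $\mathbb G_m$-fixed point. At the fixed point of $\Omega_\lambda$, the $\beta X^bY^a$ indexed by the boxes of $\lambda$ form a homogeneous basis of $U^*$. So the two labellings agree up to transposition. There is no transposition in our normalization: for $N=2$ and $M$ trivial, the simple quotients of $\Delta(M)$ have $\beta X\ne0$.

\begin{lemma}
$\CM^\circ_{N,\cO}$ is an open subscheme of $\Spec Z$.
\end{lemma}

\begin{proof}
The ring $H/\varpi$ is prime, because its associated graded ring $\F[x,y]\rtimes S_N$ is prime. So $Z/\varpi$ is a domain. As $Z[1/p]$ is normal, so is $Z$. The elements of $Z$ are integral over $P$, and hence regular on the smooth scheme $\CM_{N,\cO}$. This gives a birational map $\CM^\circ_{N,\cO}\to\Spec Z$. By Zariski's main theorem, it suffices to show that $\CM^\circ_N\to\Spec P$ has finite fibres.

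Over an algebraically closed field, consider the weighted cone $[Y,X]+\alpha\beta=t$, with $t$ a scalar variable. Suppose that $t=0$ and that $X,Y$ are nilpotent. Their commutator has rank at most one, so $X$, $Y$ and $\alpha\beta$ are simultaneously strictly triangular. Such a point lies in the null cone for $\GL_N$. By Hilbert's criterion, the invariant ring of the cone is finite over $P[t]$. Points of $\CM_N^\circ$ are simple quiver representations. So their orbits are closed, and are separated by invariants.
\end{proof}

Let $\cZ_\nu$ be the $N$-dimensional cycle of $\Delta(D_\nu)$ on $\CM^\circ_{N,\F}$, divided by $N!$. If $\Omega_\mu$ meets $\CM_N^\circ$, the coefficient of its closure in $\cZ_\nu$ is the number $a(\nu,\mu)$.

\begin{prop}\label{cycle}
On $\CM^\circ_{N,\F}$ we have
\[
[\Lambda_{z,\lambda}\otimes\F]=\sum_{\nu\ p\text{-restricted}}\Big[\bigotimes_jV(\lambda_j):L(\nu)\Big]\,\cZ_\nu .
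\]
The $a(\nu,\mu)$ are non-negative integers. They vanish unless $\mu\le\nu$, and $a(\mu,\mu)=1$.
\end{prop}

Here the multiplicities are taken for $\GL_m$ with $m\ge N$. They agree with those for $\GL_d$ when $\nu$ has at most $d$ parts \cite[Ch.~6]{Gre80}.

\begin{proof}
The module $\Delta(z,\lambda)$ is finite over $Z$ and flat over $\cO$. So the cycle of its reduction is $N!\,[\Lambda_{z,\lambda}\otimes\F]$. Since $z_j\equiv0$, that reduction is $\Delta(\operatorname{Ind}\bigotimes_jS^{\lambda_j}\otimes\F)$.

The Schur functor is exact. On Grothendieck groups it takes $\bigotimes_jV(\lambda_j)$ to this induced module, and it kills $L(\nu)$ unless $\nu$ is $p$-restricted \cite[Ch.~6]{Gre80}. This gives the formula. For the last assertions, take a single point $z_j$, invert the unitriangular matrix $[V(\lambda):L(\nu)]$, and use Lemma \ref{cells}.
\end{proof}

\section{Kisin modules of crystalline lifts}\label{conn}

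From now on we use the notations in (SET). In this section we describe the connection on $\varphi^*\M$, first modulo $\varpi$ and then integrally.

\subsection{The connection modulo $\varpi$}

\begin{lemma}\label{res}
Let $V$ be a mod $p$ representation of $G_K$ with no subrepresentation isomorphic to a power of $\eb$. Then a cocycle $G_K\to V$ that vanishes on $G_{K_\infty}$ is zero. In particular $H^1(G_K,V)\to H^1(G_{K_\infty},V)$ is injective.
\end{lemma}

\begin{proof}
Let $\hat K$ be the Galois closure of $K_\infty$. The cocycle takes values in $V^{G_{\hat K}}$. This space is zero, because $\mathrm{Gal}(\hat K/K(\zeta_p))$ is a pro-$p$ group.
\end{proof}

Let $\cM$ be the \'etale $\varphi$-module of $\rb|_{G_{K_\infty}}$. Everything we say about $\cM$ remains true after enlarging $\F$. Each lattice in $\cM$ has a basis adapted to the flag of $\rb$. In such a basis its matrix $A$ is upper triangular, and we may take the diagonal entries to be monomials.

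Suppose that $A$ and $u^hA^{-1}$ are integral, and put
\[
T\Xi=cu^{e+p-1}A^{-1}\varphi(\Xi)A .
\]
This is the Frobenius of the \'etale $\varphi$-module of $\operatorname{ad}\rb\otimes\eb^{-1}$. Let $T_{ab}$ be the operator induced on the $(a,b)$ entry. We note three facts.
\begin{itemize}
\item[(T1)] $1-T$ is bijective on $u^e\Mat_d(\F\uu)$. Indeed, $T$ raises the valuation there.
\item[(T2)] For $a\ne b$, the map $1-T_{ab}$ is injective on Laurent series. Indeed, $\chi_a/\chi_b\ne\eb$ on $G_{K_\infty}$.
\item[(T3)] $T$ fixes no nonzero integral matrix. Indeed, (T2) kills the entries below the diagonal. The diagonal entries then satisfy $x=cu^{e+p-1}\varphi(x)$, so they vanish, and (T2) kills the rest.
\end{itemize}

\begin{defn}
A lattice is \emph{admissible} if $A$ and $u^hA^{-1}$ are integral and the equation
\begin{equation}\label{adm}
\Theta=T\Theta+u^eA^{-1}A'
\end{equation}
has an integral solution.
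\end{defn}

Put $B=cu^{p-1}\varphi(\Theta)$, and let $\nabla=d/du+B$ on $\varphi^*\M$. Then \eqref{adm} says that $u^e\nabla$ preserves $\M$ and has matrix $\Theta$ there. The solution $\Theta$ is unique by (T3). It is upper triangular by (T2), and its diagonal is divisible by $u^{e-1}$.

Suppose that $\tilde\Theta$ solves \eqref{adm} for $\varphi(g)^{-1}Ag$. Then
\begin{equation}\label{gauge}
\Xi=g\tilde\Theta g^{-1}-\Theta\quad\text{satisfies}\quad\Xi=T\Xi+u^eg'g^{-1},
\end{equation}
and conversely. By (T1), admissibility does not depend on the basis, and it is enough to solve \eqref{adm} modulo $u^e$. The definition, (T1) and \eqref{gauge} also apply to deformations over $\F[\epsilon]/\epsilon^2$.

\subsection{The integral equation}
Let $\M$ be a Kisin module over $\cO'$ with matrix $A$. We recall Kisin's criterion \cite[\S1.3, \S2.1]{Kis06}; see also \cite[\S7.1]{LLLM23}. The equation
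\begin{equation}\label{true}
B^\natural=pu^{p-1}\varphi\big(A^{-1}(B^\natural A+A')\big)
\end{equation}
has a unique solution over $\cO'[1/p]\uu$, and this solution converges for $|u|<|\pi|^{1/p}$. After inverting $p$, the $G_{K_\infty}$-representation of $\M$ extends to a crystalline representation if and only if $E\cdot(d/du+B^\natural)$ preserves $\M$ near the roots of $E$. We then call $\M$ \emph{crystalline}. Its Hodge--Tate weights are the elementary divisors of $A$ at the $\pi_{ij}$.

Let $Q_i$ be the product of $\prod_j(u-\pi_{ij})^{r_{ij,1}}$ and the power of $u$ that makes $\deg Q_i=h$. Writing $\pi$ for any $\pi_{ij}$, put
\[
\cS=\prod_{m\ge0}p^{-\lfloor m/ep\rfloor}\cO\,u^m,\qquad
\cN=\prod_{m\ge0}\pi^{-\lfloor(m+h)/p\rfloor}\cO\,u^m .
\]
Then $\cN$ is an $\cO\uu$-module, and $\cS$ is a ring containing $p/\varphi(E)=c/(1+cu^{ep}/p)$.

\begin{lemma}
Division by $Q$ defines continuous maps $\quo:\cS\to\cN$ and $\rmd:\cS\to\cO[u]$. The map $\rmd$ is divisible by $\pi$ on $(u^{ep}/p)\cS$. Moreover $p\varphi(\cN)\subset\pi\cS$.
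\end{lemma}

\begin{proof}
All roots of $Q$ are divisible by $\pi$. Divide $p^{-k}u^m$ by $Q$, where $m\ge epk$. In the quotient, the coefficient of $u^b$ vanishes unless $b\le m-h$. Its $\pi$-adic valuation is at least the integer
\[
m-h-b-ek\ge-(b+h)/p .
\]
The coefficients of the remainder have valuation at least $m-h+1-ek$. This is positive when $k\ge1$, and it tends to infinity with $m$. The last assertion is the inequality $\lfloor(m+h)/p\rfloor\le e-1+e\lfloor m/e\rfloor$.
\end{proof}

We extend these maps to any complete Noetherian local $\cO$-algebra $R$ by completed tensor product. Let $A,B$ be integral matrices over $R$, with $\det A\not\equiv0\bmod\m$, such that
\begin{equation}\label{int}
QA^{-1}\quad\text{and}\quad\Theta=EA^{-1}(BA+A')\quad\text{are integral.}
\end{equation}
For a matrix $C$ over $\cN$, put
\[
\Phi(C)=u^{p-1}\Big(\frac p{\varphi(E)}\varphi(\Theta)+p\varphi(QA^{-1}CA)\Big)-B .
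\]
The map $\quo\circ\,\Phi$ is a $\pi$-adic contraction. Let $C$ be its fixed point, and define
\[
\ob(A,B)=\rmd\Phi(C).
\]
For fixed $A$, this is linear in the pair $(B,\Theta)$. If $\varpi R=0$, then
\begin{equation}\label{obp}
\ob(A,B)\equiv cu^{p-1}\varphi(\Theta)-B\pmod{u^h}.
\end{equation}
In that case $\ob=0$ implies \eqref{adm} modulo $u^e$, and hence admissibility. It also implies that $B\equiv cu^{p-1}\varphi(\Theta)\bmod u^h$ for the exact solution $\Theta$.

\begin{prop}\label{crys}
Let $\M$ be a Kisin module over $\cO'$, with $A$ and $QA^{-1}$ integral, that reduces to a lattice in $\cM$.
\begin{enumerate}
\item If $(A,B)$ satisfies \eqref{int} and $\ob(A,B)=0$, then $\M$ is crystalline and $B\equiv B^\natural\bmod Q$.
\item If $\M$ is crystalline, there is an integral $B\equiv B^\natural\bmod Q$. Every such $B$ satisfies \eqref{int} and $\ob(A,B)=0$. In particular the reduction of $\M$ is admissible.
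\end{enumerate}
\end{prop}

\begin{proof}
The matrix $B+QC$ solves \eqref{true} exactly when $\Phi(C)=QC$. Since $Q\varphi^*\M\subset\M$, this gives (1).

For (2), let $B$ be any matrix over $\cO'\uu[1/p]$ congruent to $B^\natural$ modulo $Q$. Then $\Theta$ has no poles, so $C$ and $\ob$ are defined by linearity. On the closed disc of radius $|\pi|^{1/(p-1)}$, the linear part of $\quo\circ\,\Phi$ has norm at most $|p|\,|\pi|^{-h/(p-1)}<1$. Both $C$ and $(B^\natural-B)/Q$ are fixed points there. So they are equal, and $\ob(A,B)=0$. If $B$ is integral then so is $Q\Theta$, and hence so is $\Theta$.

It remains to show that the choice with $\deg B<h$ is integral. If it is not, multiply $(B,\Theta)$ by a non-unit of $\cO'$ so that $B$ becomes integral with nonzero reduction. The reductions satisfy
\[
\Theta=u^eA^{-1}BA,\qquad B\equiv cu^{p-1}\varphi(\Theta)\pmod{u^h}.
\]
Hence $\Theta\equiv T\Theta\bmod u^e$. By (T1) and (T3), $u^e$ divides $\Theta$. So $u^h$ divides $B$, a contradiction.
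\end{proof}

\section{Shape of the reductions}\label{shape}

We first construct one admissible lattice in $\cM$. We then show that, for nondegenerate $\rb$, it is the only one with the right determinant, even infinitesimally.

\subsection{The standard lattice}
Put $t_{i,a}=\mu_{i,a}+e(d-a)$.

\begin{lemma}\label{std}
The representation $\rb$ has a crystalline lift of Serre type $\mu$. The module $\cM$ contains an admissible lattice with matrix $A=\Gamma\,[u^{t_1},\dots,u^{t_d}]$, where $\Gamma\in\GL_d(\F\uu)$ is upper triangular with constant diagonal.
\end{lemma}

\begin{proof}
Let $r_{ij,a}$ be the weights of the Serre type $\mu$. Lift $\chi_a$ to a crystalline character with weights $(r_{ij,a})_{i,j}$. Since $H^2(G_K,\chi_a/\chi_b)=0$ for $a<b$, there is an upper triangular lift of $\rb$ with this diagonal. For $a<b$, the ratio of the lifted characters has positive weights and is not cyclotomic. So $H^1_f=H^1$ at each step, and the lift is crystalline.

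Let $\M$ be its Kisin module. Its matrix is divisible by $\prod_j(u-\pi_{ij})^{r_{ij,d}}$. Twist so that the last character is trivial. The image of $\M/\varpi$ in the trivial Kisin module is an ideal $(u^{m_i})$, and the inclusion $\M\subset\varphi^*\M$ gives $m_i\ge pm_{i-1}$. So $m=0$, and $\M$ surjects onto the trivial module.

The kernel is the Kisin module of the subrepresentation. By induction, $\M$ has a triangular matrix whose $a$-th column is divisible by its diagonal entry $\text{unit}\cdot\prod_j(u-\pi_{ij})^{r_{ij,a}}$. Now reduce, and apply Proposition \ref{crys}(2).
\end{proof}

We fix such a lattice and call it the \emph{standard lattice}.

Fix $a<d$. For any admissible lattice, write
\[
A_{aa}/A_{a+1,a+1}=\gamma u^\tau,\qquad z=A_{a,a+1}/A_{a+1,a+1},
\]
with $\gamma$ constant. The $(a,a+1)$ entry of \eqref{adm} is
\begin{equation}\label{entry}
\gamma u^{\tau-e}\Theta_{a,a+1}=z'+B_{a,a+1}+z(B_{aa}-B_{a+1,a+1}).
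\end{equation}
The diagonal of $B$ is divisible by $u^{pe-1}$, and $A_{aa}$ has valuation at most $h$. So the last term is divisible by $u^{\tau-e}$. All exponents in $B$ are $\equiv-1\bmod p$, and no exponent in $z'$ is. Hence
\begin{equation}\label{zprime}
z'\in u^{\tau-e}\F\uu .
\end{equation}

Now take the standard lattice. Then $z$ is integral, and $\tau=\delta+e$ with $\delta=\mu_a-\mu_{a+1}\le p-2$. The group $H^1(G_{K_\infty},\chi_a/\chi_{a+1})$ is the cokernel of
\[
\partial y=\gamma u^\tau y-\varphi(y)
\]
on Laurent series, and $z$ represents the extension class of $\rb$. For each $i$, define integers by
\[
j_0=1-e,\qquad k_r=j_r+\tau_{i+r},\qquad k_{r+1}=pj_r\qquad(r\ge0).
\]
Then $k_0=\delta_i+1$ is prime to $p$, while $k_1,k_2,\dots$ are negative and tend to $-\infty$. Put
\[
\ell_i(z)=\sum_{r\ge0}\gamma_i\cdots\gamma_{i+r-1}\cdot(\text{coefficient of }u^{k_r}\text{ in }z_{i+r}).
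\]
The sum telescopes to zero on the image of $\partial$. So $\ell_i$ is a linear form on $H^1$.

\begin{defn}\label{nondeg}
The representation $\rb$ is \emph{nondegenerate} if $\ell_i(z)\ne0$ for all $a$ and $i$.
\end{defn}

For integral $z$ only the term $r=0$ survives. So \eqref{entry} gives
\[
\gamma_i\,\Theta_{a,a+1}(0)_i=(\delta_i+1)\,\ell_i(z).
\]
The diagonal of $\Theta(0)$ vanishes because $e\ge2$. Thus $\rb$ is nondegenerate if and only if $\Theta(0)$ is regular nilpotent at every $i$.

\begin{lemma}\label{dense}
Each $\ell_i$ is nonzero on $H^1(G_K,\chi_a/\chi_{a+1})$.
\end{lemma}

\begin{proof}
Let $V$ be the space of integral $z$ with $u^\delta\mid z'$. It has codimension $\sum_i\delta_i$ in the space of integral series, and $\ell_i(V)\ne0$. On integral series, $\partial$ is injective with image in $V$, and its cokernel has dimension $\sum_i\tau_i$. So the image of $V$ in $H^1(G_{K_\infty},\chi_a/\chi_{a+1})$ has dimension at most $ef$.

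Lemma \ref{std} applies to every choice of extension class. So by \eqref{zprime} this image contains the image of $H^1(G_K,\chi_a/\chi_{a+1})$. The latter has dimension $ef$ by Lemma \ref{res}, so the two images are equal.
\end{proof}

\subsection{Uniqueness}
For the rest of the paper $\rb$ is nondegenerate. In this subsection $A$ and $\Theta$ belong to the standard lattice.

\begin{lemma}\label{linear}
Let $y$ be a matrix of Laurent series such that $Ay-\varphi(y)A$ is integral. Suppose that $\Xi=T\Xi+u^ey'$ for some $\Xi$ with $\Xi-[y,\Theta]$ integral. Then $y$ is integral.
\end{lemma}

\begin{proof}
Suppose that the largest pole order of $y$ is $m\ge1$. Since $\varphi(y)-AyA^{-1}$ has poles of order at most $h$, we have $pm\le m+h$. So $m\le e-1$, and $u^ey'$ is integral. The equation for $\Xi$ reads
\begin{equation}\label{star}
c^{-1}u^{t_a-t_b-e-p+1}(\Xi-u^ey')_{ab}=(\Gamma^{-1}\varphi(\Xi)\Gamma)_{ab}.
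\end{equation}
The right side is a nonzero constant times $\varphi(\Xi_{ab})$, plus an integral combination of the other $\varphi(\Xi_{a'b'})$ with $a'\ge a$ and $b'\le b$. We show that $\Xi_{ab}$ is integral, by induction on $b-a$.

\emph{Step 1: $a>b$.} By induction, $(1-T_{ab})\Xi_{ab}$ is integral. The map $1-T_{ab}$ is bijective on integral series, and injective on Laurent series by (T2). So $\Xi_{ab}$ is integral.

\emph{Step 2: $a=b$.} The same argument shows that $\Xi_{aa}$ differs by an integral series from a solution $x_a$ of $x=cu^{e+p-1}\varphi(x)$. A nonzero solution has a pole of order $s=(e+p-1)/(p-1)$ at every $i$.

Suppose that $x_a\ne x_{a+1}$. Up to a constant factor and an integral series, the right side of \eqref{star} at $(a,a+1)$ is
\[
\varphi(\Xi_{a,a+1})+z\,\varphi(x_a-x_{a+1}).
\]
By nondegeneracy, this has a nonzero term with the negative exponent $\delta+1-ps=\delta+2-e-p-s$, which is prime to $p$. But the left side has valuation at least $\delta+1-p-m\ge\delta+2-e-p$. So all $x_a$ are equal. The trace of $\Xi$ is integral and $d<p$, so they vanish.

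\emph{Step 3: $a<b$.} Let $n_i\ge0$ be the pole order of $\Xi_{ab}$ at $i$. Suppose that $n_{i-1}$ is maximal and positive. By induction, \eqref{star} gives
\[
pn_{i-1}\le n_i+p-1-(t_{i,a}-t_{i,b}-e).
\]
This forces $n_{i-1}=n_i=1$ and $t_{i,a}-t_{i,b}=e$, and so the same holds for every $i$. Then $(1-T_{ab})\Xi_{ab}$ is integral, and the argument of Step 1 gives a contradiction.

\emph{Step 4.} We now know that $[y,\Theta]$ is integral. Choose $i$ such that $y_{i-1}$ has a pole of order $m$. Its leading coefficient commutes with the regular nilpotent matrix $\Theta_{i-1}(0)$. So it kills no vector with nonzero last coordinate, because such a vector is cyclic.

Hence the last column of $(\varphi(y)A)_i$ has valuation $\mu_{i,d}-pm<0$. The last column of $(Ay)_i$ has valuation at least $\mu_{i,d}-m$. So their difference is not integral, a contradiction.
\end{proof}

\begin{prop}\label{unique}
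An admissible lattice in $\cM$ whose matrix $\tilde A$ has $\det\tilde A_i$ of valuation $\sum_at_{i,a}$ for all $i$ is the standard lattice.
\end{prop}

\begin{proof}
\emph{Step 1: the diagonal.} Let the $a$-th graded piece of the lattice be $u^{m_a}$ times the standard one. Then $\tilde A_{aa}$ has valuation
\[
\tilde t_{i,a}=t_{i,a}+m_{i,a}-pm_{i-1,a}\in[0,h].
\]
The hypothesis gives $\sum_am_{i,a}=0$ for all $i$. From $\tilde t_{i,d}\ge0$ and $\mu_{i,d}\le p-2$ we get $\max_im_{i,d}\le0$. So to prove $m=0$, it suffices to show that $s=m_a-m_{a+1}$ is $\le0$ for each $a$.

The invariants of the new lattice are $\tilde\tau_i=\tau_i+s_i-ps_{i-1}$ and $\tilde z=\varphi(u^{-s})(z+\partial y)$, for some $y$. We have $\tilde\tau\ge-h$, and $\tilde z$ has poles of order at most $h$. Suppose that $s_i\ge1$. Put $\tilde j_r=j_r-s_{i+r}$ and $\tilde k_r=k_r-ps_{i+r-1}$. Then
\[
\tilde j_0\le-e,\qquad\tilde k_r=\tilde j_r+\tilde\tau_{i+r},\qquad\tilde k_{r+1}=p\tilde j_r ,
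\]
and $\ell_i(z)$ is a combination of the coefficients of $u^{\tilde k_r}$ in $\tilde z_{i+r}$.

For $r=0$ this coefficient vanishes by \eqref{zprime}, since $\tilde k_0\le\tilde\tau_i-e$ and $p\nmid\tilde k_0$. For $r\ge1$, induction gives $\tilde k_r\le-pe<-h$ and $\tilde j_r\le-pe+h<-e$. So these coefficients vanish too. Thus $\ell_i(z)=0$, contrary to nondegeneracy.

\emph{Step 2: the other entries.} By induction on $d$, the two lattices agree modulo the first line of the flag. So they differ by $g=1+y$, with $y$ strictly upper triangular and supported in the first row. Then $\tilde A=A+Ay-\varphi(y)A$.

By (T3), $\tilde\Theta-\Theta$ has the same form as $y$. So in \eqref{gauge} we have $\Xi=\tilde\Theta-\Theta+[y,\Theta]$ and $g'g^{-1}=y'$. By Lemma \ref{linear}, $y$ is integral.
\end{proof}

\section{Local models and Serre weights}\label{final}

In this section we prove Theorem \ref{thmA} and deduce the multiplicity formulas.

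\subsection{The local model theorem}
Write $\bar A,\bar\Theta,\bar B$ for the matrices of the standard lattice. Let $\bar w$ be the last standard basis vector. Put $\bar v=\bar A\bar w$ and $\nabla=d/du+\bar B$.

\begin{lemma}\label{point}
For each $i$, $(\F\uu^d,\nabla_i,\bar v_i)$ is a triple of shape $\mu_i$, and $\bar v_i$ generates it under $\nabla_i$. So it defines a point $x_i\in\Omega_{\mu_i}\cap\CM^\circ_{N_i}(\F)$.
\end{lemma}

\begin{proof}
The operator $u^e\nabla$ acts on $\M/u\M$ by the upper triangular regular nilpotent matrix $\bar\Theta(0)$. So $\bar v\wedge\dots\wedge(u^e\nabla)^{k-1}\bar v$ vanishes to order $t_d+\dots+t_{d-k+1}$ in $\bigwedge^k\varphi^*\M$. Dividing by $u^{ek(k-1)/2}$ gives the shape.

The matrix $c\varphi(\bar\Theta)$ commutes with $d/du$, so $\nabla^p\equiv-c\varphi(\bar\Theta)\bmod u$. Also $\nabla^{\mu_d}\bar v\equiv\mu_d!\,\Gamma\bar w\bmod u$, and this vector is cyclic for $\varphi(\bar\Theta)(0)$. Nakayama's lemma finishes the proof.
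\end{proof}

For an Artinian local $\cO$-algebra $R$ with residue field $\F$, consider the integral lifts $(A,B,w)$ of $(\bar A,\bar B,\bar w)$. Put $v=Aw$ and $\nabla=d/du+B$. We define three functors.
\begin{itemize}
\item $\cA(R)$ consists of the lifts that satisfy \eqref{int} and $\ob(A,B)=0$. By \eqref{obp}, its restriction to $\F$-algebras does not depend on $\lambda$.
\item $\cE(R)$ consists of the lifts such that the point of $(\nabla_i,v_i)$ lies in $\Lambda_i$ for all $i$, and the vectors $(E\nabla)^kv$, $k<d$, span the same module as the columns of $A$.
\item $\cD=\cA\cap\cE$.
\end{itemize}
We extend them to complete rings by continuity. An $\cO'$-point means a point with values in $\cO+\m_{\cO'}$.

Let $\cG$ be the smooth group functor formed by the following operations, each congruent to the identity modulo $\m$: translating $w$; adding a multiple of $Q$ to $B$; and changing the basis of $\M$,
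\[
(A,B,w)\mapsto\big(\varphi(g)^{-1}Ag,\ \varphi(g)^{-1}(B\varphi(g)+\varphi(g)'),\ g^{-1}w\big).
\]

\begin{lemma}\label{pts}
The $\cO'$-points of $\cE$ satisfy \eqref{int}. The $\cO'$-points of $\cD$ are the lifts for which $\M$ is crystalline of Hodge type $\lambda$ and $B\equiv B^\natural\bmod Q$. The deformations of $\rb|_{G_{K_\infty}}$ obtained from them are exactly the restrictions of the crystalline lifts of $\rb$ of type $\lambda$.
\end{lemma}

\begin{proof}
At a point of $\cE$, the vector $v$ has exponents $r_{ij,a}$ at $\pi_{ij}$, and its Wronskian has no other zeros in the open unit disc. A Vandermonde determinant shows that, near $\pi_{ij}$,
\begin{equation}\label{graded}
\M=\big\langle(u-\pi_{ij})^{r_{ij,a}}e_a\big\rangle_a
\end{equation}
for a horizontal basis $(e_a)$. So $QA^{-1}$ and $\Theta$ have no poles, and they are integral by Weierstrass division. If also $\ob=0$, then $\M$ is crystalline of type $\lambda$ by Proposition \ref{crys}(1).

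Conversely, let $\M$ be crystalline of type $\lambda$, with $B\equiv B^\natural\bmod Q$. The lift lies in $\cA$ by Proposition \ref{crys}(2). By Nakayama's lemma the $(E\nabla)^kv$ form a basis of $\M$. Near $\pi_{ij}$ the lattice $\M$ is stable under $(u-\pi_{ij})\nabla$, so it has the form \eqref{graded}. Its cyclic vector $v$ then has exponents $r_{ij,a}$. So the lift lies in $\cE$.

Now take a crystalline lift of $\rb$ of type $\lambda$. Its Kisin module reduces to the standard lattice, by Propositions \ref{crys}(2) and \ref{unique}. By \eqref{obp} we can choose $B\equiv B^\natural\bmod Q$ lifting $\bar B$. So the lift comes from $\cD$.

Finally, let $M$ be the $G_{K_\infty}$-lattice of an $\cO'$-point of $\cD$. Then $M[1/p]$ is a crystalline representation of $G_K$. Its residual constituents are the $\chi_a$, because $G_{K_\infty}$ surjects onto the tame quotient of $G_K$. Let $\mathcal B_\infty\subset\mathcal B$ be the $\cO'$-algebras generated by $G_{K_\infty}$ and $G_K$ in $\End M[1/p]$.

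The characters $\chi_a$ are distinct. So $\mathcal B_\infty$ contains orthogonal rank one idempotents $\epsilon_a$ belonging to them, and $\epsilon_a\mathcal B\epsilon_a=\cO'\epsilon_a$. If $\mathcal B_\infty\neq\mathcal B$, then $\mathcal B_\infty$ does not surject onto $\mathcal B/(\m_{\cO'},\mathrm{rad}^2)$. This gives a nonsplit extension of some $\chi_b$ by some $\chi_a$, with $a\ne b$, that splits on $G_{K_\infty}$. That contradicts Lemma \ref{res}.

So $G_K$ preserves $M$ and the flag of its reduction. This reduction and $\rb$ are triangular, have the same diagonal, and agree on $G_{K_\infty}$. If they differed, a differing entry nearest the diagonal would give a nonzero cocycle, again contradicting Lemma \ref{res}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
If some $x_i\notin\Lambda_i$, then $\cD$ is empty, and there is no lift by Lemma \ref{pts}. Otherwise, let $R_x$ be the completed local ring of $\prod_i\Lambda_i$ at $(x_i)$. It is reduced and $\cO$-flat.

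\emph{Step 1: $\cD\to\Spf R_x$ is smooth.} A point of $\cE$ is a suitable pair $(B,v)$ together with a basis of the span of the $(E\nabla)^kv$. So $\cE\to\Spf R_x$ is smooth by Proposition \ref{chart}(2). Every point of $\cE$ therefore lifts to a power series ring over $R_x$, in which $\cO'$-points are dense. So closed conditions on $\cE$ can be checked on $\cO'$-points. In particular \eqref{int} holds on $\cE$, and $\cD$ is the zero locus of $\ob$.

It suffices to show that the differential of $\ob$ is surjective on the relative tangent space of $\cE$ over $R_x$. That space contains two kinds of vectors.
\begin{itemize}
\item A change of basis of $\varphi^*\M$ alone. It adds an arbitrary element of $\nabla(\End\varphi^*\M)$ to $B$, and it fixes $\Theta$.
\item The feedback $B\mapsto B+\epsilon\,\bar v\otimes\xi$, with $A$ and $w$ fixed. It fixes the point of $\CM$ by Proposition \ref{chart}(3). It changes $\Theta$ by $\epsilon u^e\,\bar w\otimes\xi\bar A$, so it fixes $\varphi(\Theta)$ modulo $u^h$.
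\end{itemize}
By \eqref{obp}, in both cases $\ob$ changes by minus the change in $B$. By Lemma \ref{point} and Proposition \ref{chart}(4), every change in $B$ is a sum of two such changes. This proves smoothness.

Closed conditions on $\cD$ can now also be checked on $\cO'$-points. So Lemma \ref{pts} shows that $\cG$ preserves $\cD$.

\emph{Step 2: rigidity.} Suppose that $\eta\in\cD(R)$ and $\tilde\eta\in\cA(R)$ give the same deformation of $\cM$. So $\tilde A=\varphi(g)^{-1}Ag$, for a matrix $g\equiv1\bmod\m$ of Laurent series. We claim that $g$ is integral and that $\tilde\eta\in\cG(R)\eta$.

By induction on the length of $R$, we may assume that $\tilde\eta\equiv\eta$ and $g\equiv1$ modulo an ideal $(\epsilon)$ killed by $\m$. Write $g=1+\epsilon y$. The difference $\tilde\eta-\eta$ is a tangent vector of $\cA$. So $\bar A+\epsilon(\bar Ay-\varphi(y)\bar A)$ is admissible over $\F[\epsilon]/\epsilon^2$. By \eqref{gauge} and Lemma \ref{linear}, $y$ is integral.

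We may now assume that $\tilde A=A$. Then (T3) and \eqref{obp} give $\tilde B\equiv B\bmod Q$. This proves the claim.

\emph{Step 3: $\cD\to\Spf R^\lambda$ is smooth.} By nondegeneracy, $\rb|_{G_{K_\infty}}$ has only scalar endomorphisms. Let $R_\infty$ be its pro-Artinian universal deformation ring. We check on tangent spaces that $R_\infty\to R^\lambda$ is surjective. Since $d<p$, we have $\operatorname{ad}\rb=\operatorname{ad}^0\rb\oplus\F$. Lemma \ref{res} applies to $\operatorname{ad}^0\rb$. On $R^\lambda$ the determinant is constant on inertia, and $G_K=I_KG_{K_\infty}$. This deals with the summand $\F$.

By Lemma \ref{pts}, the map $\cD\to\Spf R_\infty$ factors through $\Spf R^\lambda$. By Step 2, $\cD/\cG$ is a subfunctor of $\Spf R^\lambda$. Since $\cD$ commutes with fibre products and $\cG$ is smooth, this subfunctor satisfies Schlessinger's conditions \cite{Sch68}. So it is represented by a quotient of $R^\lambda$. It contains all $\cO'$-points of $R^\lambda$, by Lemma \ref{pts}. As $R^\lambda$ is reduced and flat, $\cD/\cG=\Spf R^\lambda$. In particular $R^\lambda\ne0$, which proves (1).

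\emph{Step 4.} By Steps 1 and 3, there is a map $\Spf R^\lambda\llbracket s_1,\dots,s_n\rrbracket\to\cD$ over $R^\lambda$ whose composite $\psi$ to $\Spf R_x$ is surjective on tangent spaces. Take a point of the source, and suppose that its image under $\psi$ lifts along a small extension. Then its image in $\cD$ lifts, so its image in $\Spf R^\lambda$ lifts, and so the point itself lifts. Together with the surjectivity on tangent spaces, this shows that $\psi$ is smooth. This proves (2).
\end{proof}

\subsection{Application to Breuil--M\'ezard multiplicities}

\begin{proof}[Proof of Theorem \ref{thmB}]
Hilbert--Samuel multiplicities are unchanged by formal variables, and are multiplicative in products. So Theorem \ref{thmA} and Proposition \ref{cycle} give the formula, with
\[
\prod_i\Big[\bigotimes_jV(\lambda_{ij}):L(\nu_i)\Big]
\]
in place of $[V(\lambda):F(\nu)]$. Only $\nu_i\ge\mu_i$ contribute, since $x_i$ has shape $\mu_i$. Such $\nu_i$ have at most $d$ parts, and $\nu_{i,d}\le p-2$.

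For these $\nu$ the two coefficients agree. Indeed, the only other tuple of $p$-restricted partitions that can give $F(\nu)$ is obtained by adding $p-1$ to all parts, and it has larger size. If some $\nu'_i$ is not $p$-restricted, then by Steinberg's theorem $\bigotimes_iL(\nu_i')$ agrees on $\GL_d(k)$ with a polynomial representation of smaller total degree. By induction, its constituents come from $p$-restricted partitions of smaller total size. So $F(\nu)$ is not among them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
We use the following facts from \cite[\S\S4.8, 5.5, 6.5]{EG23}, dualized to match our sign convention. The successive extensions $\rb$ in (SET), with varying unramified twists, form a dense subset of a component $\cX_\mu$ of the reduced stack. The special fibre of a crystalline stack of regular weight is supported on a union of components. Its versal rings are the $R^\lambda/\varpi$.

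By Lemma \ref{dense}, after enlarging $\cO$ we can choose a nondegenerate $\rb$ at which the reduced stack is smooth. Let $R_0$ be the versal ring of the reduced stack at $\rb$. For every $\lambda$, the ring $(R^\lambda/\varpi)_{\rm red}$ is either zero or $R_0$. The multiplicity we want is the generic length of $R^\lambda/\varpi$. By Proposition \ref{cycle}, we must show that it is the multiplicity of $\prod_i\Omega_{\mu_i}$ in $\prod_i\Lambda_i\otimes\F$.

If $R^\lambda=0$, then some $x_i\notin\Lambda_i$, and both numbers vanish. Otherwise, by Theorem \ref{thmA}, $R_x/\varpi$ has a single minimal prime and the same generic length as $R^\lambda/\varpi$. It remains to see that this branch belongs to $\prod_i\Omega_{\mu_i}$.

Put $R=(R_x/\varpi)_{\rm red}$, and lift the tautological point to $\tilde\eta\in\cD(R)$. Its Galois deformation factors through $R_0$. By Lemma \ref{std}, $R_0$ is also a quotient of the deformation ring of Serre type $\mu$. Let $\cD^\mu$ be the functor $\cD$ for that type. Then the same deformation comes from a point of $\cD^\mu(R)$. The functor $\cA$ is the same for both types on $\F$-algebras, so Step 2 above gives $\tilde\eta\in\cD^\mu(R)$.

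Hence the branch lies in $\prod_i\Lambda_{\mu_i}\otimes\F$. By Lemma \ref{cells}, this scheme coincides with $\prod_i\Omega_{\mu_i}$ near $(x_i)$.
\end{proof}

\begin{rem}\label{gao}
The lifts counted here are usually not upper triangular. Take $d=e=2$, $f=1$ and $p\ge7$, with weights $\{0,3\}$ and $\{0,2\}$, and take $\mu=(2,1)$. By Theorem \ref{thmC}, a general $\rb\in\cX_\mu$ has a crystalline lift with these weights. Its characters on inertia are $\omega_0^4$ and $\omega_0$. A reducible lift would give $\omega_0^5,1$ or $\omega_0^3,\omega_0^2$.

So Proposition 3.1.4 and Theorem 4.1.3 of \cite{Gao15}, which are deduced there from the existence of adapted bases, fail as stated. The source of the problem appears to be the estimate (Coe-1) in the proof of \cite[Prop.~2.1.8]{Gao15}. It holds for elements of $1\otimes\M$, but is applied to all of $\varphi^*\M$.
\end{rem}

\begin{thebibliography}{LLLM23}

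\bibitem[Bar21]{Bar21} R.~Bartlett, Degenerating products of flag varieties and applications to the Breuil--M\'ezard conjecture, arXiv:2108.04094.

\bibitem[Bar23]{Bar23} R.~Bartlett, Cycles relations in the affine grassmannian and applications to Breuil--M\'ezard for $G$-crystalline representations, arXiv:2305.06455.

\bibitem[BLL26]{BLL26} R.~Bartlett, B.~V.~Le Hung and B.~Levin, Resolutions of spaces of crystalline representations and modularity, with an appendix by A.~Dotto, arXiv:2604.17466.

\bibitem[Bel12]{Bel12} G.~Bellamy, Rational Cherednik algebras and Schubert cells, arXiv:1210.3870.

\bibitem[Bel13]{Bel13} G.~Bellamy, Endomorphisms of Verma modules for rational Cherednik algebras, arXiv:1312.7524.

\bibitem[BM02]{BM02} C.~Breuil and A.~M\'ezard, Multiplicit\'es modulaires et repr\'esentations de $\GL_2(\Z_p)$ et de $\mathrm{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$ en $\ell=p$, \emph{Duke Math. J.} 115 (2002).

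\bibitem[EG23]{EG23} M.~Emerton and T.~Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Stud. 215, 2023.

\bibitem[EtG02]{EtG02} P.~Etingof and V.~Ginzburg, Symplectic reflection algebras, Calogero--Moser space, and deformed Harish-Chandra homomorphism, \emph{Invent. Math.} 147 (2002).

\bibitem[FL23]{FL23} T.~Feng and B.~V.~Le Hung, Mirror symmetry and the Breuil--M\'ezard conjecture, preprint, 2023.

\bibitem[Gao15]{Gao15} H.~Gao, Adapted bases of Kisin modules and Serre weights, arXiv preprint, 2015.

\bibitem[GHS18]{GHS18} T.~Gee, F.~Herzig and D.~Savitt, General Serre weight conjectures, \emph{J. Eur. Math. Soc.} 20 (2018).

\bibitem[GLS15]{GLS15} T.~Gee, T.~Liu and D.~Savitt, The weight part of Serre's conjecture for $\GL(2)$, \emph{Forum Math. Pi} 3 (2015).

\bibitem[Gre80]{Gre80} J.~A.~Green, \emph{Polynomial representations of $\GL_n$}, Lecture Notes in Math. 830, 1980.

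\bibitem[Kis06]{Kis06} M.~Kisin, Crystalline representations and $F$-crystals, in \emph{Algebraic geometry and number theory}, Progr. Math. 253, 2006.

\bibitem[Kis08]{Kis08} M.~Kisin, Potentially semi-stable deformation rings, \emph{J. Amer. Math. Soc.} 21 (2008).

\bibitem[LLLM23]{LLLM23} D.~Le, B.~V.~Le Hung, B.~Levin and S.~Morra, Local models for Galois deformation rings and applications, \emph{Invent. Math.} 231 (2023).

\bibitem[MTV14]{MTV14} E.~Mukhin, V.~Tarasov and A.~Varchenko, Bethe algebra of Gaudin model, Calogero--Moser space, and Cherednik algebra, \emph{Int. Math. Res. Not.} (2014).

\bibitem[Sch68]{Sch68} M.~Schlessinger, Functors of Artin rings, \emph{Trans. Amer. Math. Soc.} 130 (1968).

\bibitem[Wil98]{Wil98} G.~Wilson, Collisions of Calogero--Moser particles and an adelic Grassmannian, \emph{Invent. Math.} 133 (1998).

\end{thebibliography}

\end{document}
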